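\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\set}[1]{\llbracket #1 \rrbracket}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Aut}{Aut}

\title[Integrability of the Potts model on maps]{The three- and four-state Potts models on cubic maps are integrable}
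\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the all-genus partition function of the four-state Potts model on cubic maps is governed by a Kac--Wakimoto hierarchy of type $D_4^{(1)}$, and that of the three-state model on quartic maps by a hierarchy of type $E_6^{(1)}$. For three states on cubic maps this gives a deformation of the Toda equation. As an application we obtain recurrences that count these coloured maps in all genera in polynomial time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $q$-state Potts model on random maps counts graphs embedded in oriented surfaces whose vertices are coloured in $q$ colours, with a weight $\nu$ for each monochromatic edge. Kazakov~\cite{Kaz88} introduced it as an integral over $q$ Hermitian matrices. It is a basic model of matter coupled to two-dimensional gravity, and it contains the enumeration of properly coloured maps.

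For $q=1$ and for the Ising model $q=2$~\cite{Kaz86}, the partition function that collects all genera is a tau function of the KP and Toda hierarchies. This is the source of the Goulden--Jackson recurrence for triangulations~\cite{GJ} and of its relatives~\cite{CC}. Recently Bousquet-M\'elou, Carrance, and Louf~\cite{BCL} derived from the KP equation a closed differential equation for the Ising model on cubic maps, and used it to compute this model in all genera in polynomial time.

For $q\geq 3$ much is known on the sphere, see~\cite{Daul,EB,ZJ,BBM,BBG,ANW,BN}, and the related $O(n)$ model can be solved one genus at a time by topological recursion~\cite{BE}. However, the usual proof of integrability breaks down. The matrices interact along a complete graph rather than a chain, and the eigenvalue integral acquires a negative power of the Vandermonde determinant. Hirota equations are known for Kostov's $ADE$ height models~\cite{Kos}, but those are different matrix integrals. To our knowledge, it has remained open whether the Potts matrix model is integrable for any $q\geq3$, and whether its all-genus partition function satisfies a closed equation.

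In this paper we answer both questions affirmatively for $q=3,4$ on cubic maps and for $q=3$ on quartic maps, at every temperature and in an external field.

The strategy comes from the proof by Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{ABDKS} that topological recursion on a rational curve is KP integrable. They show that a symmetry of the hierarchy, defined at first by a local expansion, makes sense at every point of the curve. A deformation of the data is an integral of such symmetries, so integrability can be transported from a known case. Here the symmetry is the insertion of one eigenvalue of an auxiliary matrix, the deformation parameter is the fugacity of the eigenvalues, and the known case is a product of $q$ decoupled Gelfand--Dickey tau functions. The new point is that this insertion is a root current of $D_4^{(1)}$ or $E_6^{(1)}$.

We state the result in Section~\ref{sec:main} and collect the facts on integrable hierarchies that we use in Section~\ref{sec:background}.

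\subsection{Main theorem}\label{sec:main}

A \emph{map} is a connected graph with at least one edge, loops and multiple edges allowed, embedded in a closed oriented surface so that all faces are discs. Maps are considered up to orientation preserving homeomorphisms. Fix integers $q$ and $d\geq 3$ and consider the following data:
\begin{itemize}
\item maps $\mathfrak m$ whose vertices have degree $d$ (inner vertices) or degree $1$ (leaves);
\item arbitrary colourings $c$ of their vertices by $1,\dots,q$;
\item the weight $P_{ij}=w_iw_j+u_i\delta_{ij}$ for an edge whose ends have colours $i$ and $j$.
\end{itemize}
The free energy and the partition function are
\begin{equation}\label{eq:F}
F(N)=\sum_{\mathfrak m}\frac{t^{\#\text{inner vertices}}\,N^{\#\text{faces}}}{|\Aut\mathfrak m|}
\sum_{c}\ \prod_{\text{edges }vv'}P_{c(v)c(v')}\prod_{\text{leaves }v}s_{c(v)},
\qquad Z_N=e^{F(N)}.
\end{equation}
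They belong to $\Q[N,u,w][[t,s]]$. The usual Potts model is the case $s_j=0$, $w_j=1$, $u_j=\nu-1$. Setting $u_j=w_j=0$ removes the colour $j$.

Let $D_j$ be the Hirota derivative in $s_j$, that is, $R(D)\,A\cdot B=R(\partial_y)A(s+y)B(s-y)|_{y=0}$ for a polynomial $R$. We also need the derivations
\begin{equation}\label{eq:xi}
\xi_j=w_j^2\sum_iw_i\partial_{w_i}+2u_j\bigl(w_j\partial_{w_j}+u_j\partial_{u_j}\bigr),
\qquad\text{which satisfy}\quad \xi_jP_{ik}=2P_{ij}P_{jk},
\end{equation}
and we write $D_{\xi_j}A\cdot B=(\xi_jA)B-A(\xi_jB)$. Finally, put $m=d-1$ and
\begin{equation}
G_N=\prod_{i=0}^{N-1}i!,\qquad
c_r=\prod_{|i|<|r|}(N+i)^{|r|-|i|},\qquad
\kappa=\prod_{j=1}^q\bigl(-t\,u_jw_j^{m-1}\bigr).
\end{equation}

\begin{theorem}\label{th:main}
Let $(q,d)=(4,3)$ or $(q,d)=(3,4)$.

\textup{(i)} Let $u_j,w_j$ be nonzero complex numbers. Choose $\gamma_j\in\Bbbk=\C((t^{1/m}))$ with $\gamma_j^m=-tu_j/w_j$, put $K=\prod_j\gamma_jw_j$, and put $\beta_j=-1/(2tu_j)$ if $d=3$ and $\beta_j=0$ if $d=4$. There is a tau function $\Theta$ of the Kac--Wakimoto hierarchy of type $D_4^{(1)}$, respectively $E_6^{(1)}$, with coefficients in $\Bbbk[[\eta]]$, whose restriction to $T_{j,1}=s_j/\gamma_j$ and $T_{j,n}=0$, $n>1$, is the grand canonical partition function
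\begin{equation}\label{eq:grand}
\theta_1\cdots\theta_q\sum_{N\geq0}\eta^N\,G_N\,K^{N(N-1)/2}\,e^{N\sum_j\beta_js_j}\,Z_N\,\ket{N}.
\end{equation}
Here $\theta_j$ is an invertible element of $\Bbbk[[s_j]]$.

\textup{(ii)} For $(q,d)=(4,3)$ we have, identically in $N,u,w$,
\begin{multline}\label{eq:cubic}
\sum_{r\in2\Z}\kappa^{r^2/2}\,c_r\Bigl(D_1-\frac{r}{tu_1}\Bigr)\Bigl(D_2-\frac{r}{tu_2}\Bigr)Z_{N+r}\cdot Z_{N-r}\\
=w_1w_2\sum_{r\in1+2\Z}\kappa^{(r^2-1)/2}\,c_r\,(r-tu_3D_3)(r-tu_4D_4)\,Z_{N+r}\cdot Z_{N-r}.
\end{multline}

\textup{(iii)} For $(q,d)=(3,4)$ we have, identically in $N,u,w$,
\begin{multline}\label{eq:quartic}
\sum_{r\in3\Z}\kappa^{r^2/3}\,c_r\,D_1D_2\,Z_{N+r}\cdot Z_{N-r}\\
=w_1w_2\sum_{r\in1+3\Z}\kappa^{(r^2-1)/3}\,c_r\Bigl(\frac{4r+2}{3}-tu_3\bigl(D_3^2+D_{\xi_3}+4rNP_{33}\bigr)\Bigr)Z_{N+r}\cdot Z_{N-r}.
\end{multline}
\end{theorem}

The hierarchies, their times $T_{j,n}$, and the vectors $\ket N$ are introduced below, see Definition~\ref{def:KW}. Only finitely many $r$ contribute to each power of $t$, and the denominators in~\eqref{eq:cubic} cancel against $\kappa$. Each of the two equations determines its model from the scalar case $N=1$, see Corollary~\ref{cor:poly}.

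\begin{remark}
The root system is read off from the model: its Dynkin diagram is a star with one leg of $d-2$ nodes for each colour. For $q,d\geq3$ this diagram is of finite or affine type exactly when $(q,d)$ is $(3,3)$, $(4,3)$, or $(3,4)$. We make no claim for the other pairs, in particular for $q\geq5$.
\end{remark}

\subsection{Background}\label{sec:background}

From now on $(q,m)=(4,2)$ or $(3,3)$, unless stated otherwise. In both cases
\begin{equation}\label{eq:balance}
q=m(q-2).
\end{equation}
The letters $\epsilon,\epsilon'$ denote $m$-th roots of unity.

Consider the lattice of integer arrays $\alpha=\sum\alpha_{j,\epsilon}\be_{j,\epsilon}$, $1\leq j\leq q$, such that the \emph{rank} $r_\alpha=\sum_\epsilon\alpha_{j,\epsilon}$ does not depend on $j$. Equip it with the form
$(\alpha,\alpha')=\sum\alpha_{j,\epsilon}\alpha'_{j,\epsilon}-(q-2)r_\alpha r_{\alpha'}$.
This is the root lattice of the affine star described above. Its radical is spanned by the array with all entries equal to $1$, and the quotient $Q$ is the root lattice $D_4$, respectively $E_6$. The roots of $Q$ are the classes of
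\begin{equation}
\be_{j,\epsilon}-\be_{j,\epsilon'}\quad(\epsilon\neq\epsilon',\ \text{rank }0),
\qquad
\pm(\be_{1,\epsilon_1}+\dots+\be_{q,\epsilon_q})\quad(\text{rank }\pm1).
\end{equation}
For $m=2$ the two signs give the same classes. Thus there are $8+16$, respectively $18+27+27$, roots.

Let $T_{j,n}$, where $1\leq j\leq q$, $n\geq1$, $m\nmid n$, be variables of degree $n$. Let $\ket N$, $N\in\Z/m\Z$, be a basis of $\C^m$. For $\alpha\in Q$ put $\hat\alpha_{j,n}=\sum_\epsilon\alpha_{j,\epsilon}\epsilon^n$ and $\zeta_\alpha=\prod_{j,\epsilon}\epsilon^{\alpha_{j,\epsilon}}$, and define
\begin{gather}
\Gamma_\alpha(\lambda)=\exp\Bigl(\sum_{j,n}\hat\alpha_{j,n}\lambda^nT_{j,n}\Bigr)
\exp\Bigl(-\sum_{j,n}\hat\alpha_{j,-n}\frac{\lambda^{-n}}{n}\partial_{T_{j,n}}\Bigr),\\
U_\alpha\ket N=\zeta_\alpha^N\ket{N+r_\alpha},\qquad E_\alpha(\lambda)=U_\alpha\Gamma_\alpha(\lambda).
\end{gather}
Commuting the exponentials and using~\eqref{eq:balance}, we get
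$\Gamma_\alpha(\lambda)\Gamma_{\alpha'}(\lambda')=\cN_{\alpha\alpha'}(\lambda'/\lambda)\,{:}\Gamma_\alpha(\lambda)\Gamma_{\alpha'}(\lambda'){:}$ with
\begin{equation}\label{eq:contraction}
\cN_{\alpha\alpha'}(h)=(1-h^m)^{-(q-2)r_\alpha r_{\alpha'}}\prod_{j,\epsilon,\epsilon'}(1-h\epsilon'/\epsilon)^{\alpha_{j,\epsilon}\alpha'_{j,\epsilon'}}.
\end{equation}
On the tensor square of $\C[T]\otimes\C^m$, with variables $T'$ and $T''$, consider the operator
\begin{multline}\label{eq:Omega}
\Omega=m^{-q}\sum_{\text{roots }\alpha}[\lambda^0]\;U_\alpha\Gamma_\alpha(\lambda)\otimes U_\alpha^{-1}\Gamma_{-\alpha}(\lambda)\\
-\sum_{j,n}\frac nm\,(T'_{j,n}-T''_{j,n})(\partial_{T'_{j,n}}-\partial_{T''_{j,n}})-q\,\frac{m^2-1}{12m}.
\end{multline}

\begin{theorem}[\cite{Lep,KP,KW}]\label{th:casimir}
The operator $\Omega$ commutes with $A\otimes1+1\otimes A$, where $A$ is $T_{j,n}$, or $\partial_{T_{j,n}}$, or any coefficient of $E_\alpha(\lambda)$ for a root $\alpha$.
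\end{theorem}

This is the invariance of the Casimir operator in a twisted realization of the basic representation. We match the normalizations in Appendix~\ref{sec:appendix}. All these operators are homogeneous, and $\Omega$ has degree $0$. Hence they act on formal power series with coefficients in any commutative $\C$-algebra, and the theorem remains valid there.

\begin{definition}[\cite{KW}]\label{def:KW}
A vector of formal power series $\Theta=\sum_{N\in\Z/m\Z}\Theta_N(T)\ket N$ is a \emph{tau function of the Kac--Wakimoto hierarchy} if $\Omega(\Theta\otimes\Theta)=0$.
\end{definition}

We also recall the Gelfand--Dickey hierarchy, see~\cite{DJKM,SW,AvM,Dic}. Let $\Bbbk\supseteq\C$ be a field. Consider one set of variables $T_n$, $m\nmid n$, and put $\partial=\partial_{T_1}$. Any operator $\partial^m+a_{m-2}\partial^{m-2}+\dots+a_0$ with coefficients in $\Bbbk[[T_1]]$ is the initial value of a unique solution $L$ of $\partial_{T_n}L=[(L^{n/m})_+,L]$. This solution has a tau function $\theta\in\Bbbk[[T]]$ with $\theta(0)=1$ and $a_{m-2}=m\,\partial^2\log\theta$, and the following holds.
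\begin{itemize}
\item[(G1)] The system $L\psi=x\psi$, $\partial_{T_n}\psi=(L^{n/m})_+\psi$ has a unique solution $\psi(T;x,v)$ with a given initial vector $v=(\psi,\dots,\partial^{m-1}\psi)|_{T=0}$. Its Taylor coefficients are polynomial in $x$ and linear in $v$.
\item[(G2)] Let $[z^{-1}]=(z^{-n}/n)_n$. The function $\Psi(T,z)=e^{\sum T_nz^n}\theta(T-[z^{-1}])/\theta(T)$ solves this system with $x=z^m$, and
\[
\theta\,\Wr\bigl(\Psi(T,z_1),\dots,\Psi(T,z_N)\bigr)=\Delta(z)\,e^{\sum_{b,n}T_nz_b^n}\,\theta\Bigl(T-\sum_b[z_b^{-1}]\Bigr).
\]
\item[(G3)] We have $\theta=e^A\cdot1$, where $A$ is an infinite linear combination of the $T_n$ and of the coefficients of positive powers of $\lambda$ in the operators $\Gamma_{\be_\epsilon-\be_{\epsilon'}}(\lambda)$.
\end{itemize}
Here $\Wr$ is the Wronskian and $\Delta$ is the Vandermonde determinant. Property (G3) says that the big cell of the $m$-reduced Sato Grassmannian is the orbit of the vacuum under the negative loop group, written in the principal realization of $\widehat{\mathfrak{sl}}_m$.

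\subsection{Applications}

For three colours on cubic maps the sums in~\eqref{eq:cubic} truncate, and the edge weights may be arbitrary. We obtain
\begin{multline}\label{eq:three}
\partial_{s_1}\partial_{s_2}F(N)=N\Bigl(P_{12}-t\,(P_{12}P_{33}-P_{13}P_{23})\,\partial_{s_3}\bigl(F(N+1)-F(N-1)\bigr)\Bigr)\\
\times e^{F(N+1)-2F(N)+F(N-1)}
\end{multline}
for every symmetric $3\times3$ matrix $P$, see Corollary~\ref{cor:three}. Without the third colour this is the Toda equation of the two-matrix model. Eliminating the leaves turns~\eqref{eq:three} into an explicit recurrence for coloured cubic maps of all genera, see Corollary~\ref{cor:recurrence}. In all the cases considered here the partition function is computable in polynomial time, which extends the result of~\cite{BCL} from two states to three and four.

\subsection{Organization of the paper}

In Section~\ref{sec:symmetries} we continue the vertex operators of rank one to finite values of the spectral parameter. In Section~\ref{sec:proof} we show that the Potts model is generated from the decoupled solution by these symmetries, and we prove Theorem~\ref{th:main}. Section~\ref{sec:generalized} allows some of the vertices to have arbitrary degrees. Section~\ref{sec:application} contains the enumerative consequences. Appendix~\ref{sec:appendix} derives Theorem~\ref{th:casimir} from its standard form.

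\subsection{Notation}
\begin{itemize}
\item $\set\ell=\{1,\dots,\ell\}$, and $x_I=(x_b)_{b\in I}$, listed in increasing order of $b$.
\item $[\lambda^k]$ extracts the coefficient of $\lambda^k$.
\item $\Delta(x)=\prod_{b<c}(x_c-x_b)$.
\item $\Wr(f_1,\dots,f_N)=\det(\partial^{i-1}f_b)_{i,b=1}^N$. For functions of the times the derivative is taken in the first time, and for functions of $s_j$ it is taken in $s_j$.
\end{itemize}

\section{Global symmetries}\label{sec:symmetries}

For each $j\in\set q$ fix a solution $L_j$ of the Gelfand--Dickey hierarchy over $\Bbbk$ in the variables $T_j=(T_{j,n})_n$, with the associated $\theta_j$, $\psi_j$, and $\Psi_j$. For $b\in\set\ell$ let $x_b$ be an indeterminate, and let $v_{1,b},\dots,v_{q,b}$ be vectors of $m$ indeterminates. For $I\subseteq\set\ell$ define
\begin{equation}\label{eq:tauI}
\tau_I=\frac{1}{\Delta(x_I)^{q-2}}\prod_{j=1}^q\Bigl(\theta_j\,\Wr\bigl(\psi_j(T_j;x_b,v_{j,b})\bigr)_{b\in I}\Bigr)\;\ket{\#I}.
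\end{equation}
This expression is symmetric under permutations of the points $(x_b,v_{1,b},\dots,v_{q,b})$, $b\in I$.

\begin{theorem}\label{th:global}
For every $\ell\geq0$ we have
\begin{equation}\label{eq:global}
\Omega\sum_{I\sqcup J=\set\ell}\tau_I\otimes\tau_J=0.
\end{equation}
\end{theorem}

Equivalently, $\sum_I\tau_I\prod_{b\in I}\varepsilon_b$ is a tau function when $\varepsilon_b^2=0$. In this sense the insertion of one more point, at any value of $x$ and with any eigenfunctions, is an infinitesimal symmetry of the hierarchy.

These symmetries can be integrated over $x$. Take $\Bbbk=\C((t^{1/m}))$ and $\cR_\ell=\C[x_1,\dots,x_\ell]((t^{1/m}))$. Let $\int\cdot\,d\rho(x)$ be a linear functional on $\C[x]$ with values in a commutative $\C$-algebra. We apply it to elements of $\cR_\ell$ coefficientwise in $t$.

\begin{corollary}\label{cor:global}
Let $v_1(x),\dots,v_q(x)\in\cR_1^m$, and substitute $v_{j,b}=v_j(x_b)$ in~\eqref{eq:tauI}. Then
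\begin{equation}\label{eq:Theta}
\Theta=\sum_{N\geq0}\frac{\eta^N}{N!}\int\tau_{\set N}\;d\rho(x_1)\cdots d\rho(x_N)
\end{equation}
is a tau function of the Kac--Wakimoto hierarchy.
\end{corollary}

\begin{proof}
After the substitution, the Taylor coefficients of each Wronskian are antisymmetric in $x_I$, hence divisible by $\Delta(x_I)$. So the coefficients of $\tau_I$ lie in $\cR_\ell$ and the integrals are defined. Multiplied by $\Delta(x_{\set\ell})^{q-2}$, Equation~\eqref{eq:global} is a collection of polynomial identities. Since $\cR_\ell$ is an integral domain, \eqref{eq:global} remains valid after the substitution. Its integral over $x_1,\dots,x_\ell$ is $\ell!\,[\eta^\ell]\,\Omega(\Theta\otimes\Theta)$.
\end{proof}

\begin{remark}
Writing an eigenvalue integral as the exponential of an integrated vertex operator is a classical device, see~\cite{KMMMP,Kos}, and each factor of the product in~\eqref{eq:tauI} is a Darboux--Crum transform of $\theta_j$. Bilinear equations attached to star-shaped diagrams also govern the Gromov--Witten theory of orbifold lines~\cite{MST,Mil}. Those results concern other tau functions, and we do not use them.
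\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:global}]
First, let $\ell=0$. The constant vector $\ket0$ is a tau function. Indeed, the root $\alpha$ contributes $m^{-q}\zeta_\alpha^{r_\alpha}\ket{r_\alpha}\otimes\ket{-r_\alpha}$ to $\Omega(\ket0\otimes\ket0)$. The roots of rank $0$ give $8/16$, respectively $18/27$, which cancels the constant in~\eqref{eq:Omega}. The roots of each nonzero rank give zero, because $\sum_\epsilon\epsilon=0$.

We have $U_\alpha\ket0=\ket0$ for $\alpha$ of rank $0$. Hence (G3) gives $\tau_\emptyset=\theta_1\cdots\theta_q\ket0=e^A\ket0$, where $A$ is a sum of operators of positive degree from Theorem~\ref{th:casimir}. Therefore $\Omega(\tau_\emptyset\otimes\tau_\emptyset)=0$.

Next, we prove~\eqref{eq:global} for points near $x=\infty$ and special eigenfunctions. Work over the field $\mathbb K=\Bbbk((\lambda_1^{-1}))\cdots((\lambda_\ell^{-1}))$ and put $x_b=\lambda_b^m$. Choose roots of unity $\epsilon_{j,b}$ arbitrarily, and set
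\[
z_{j,b}=\epsilon_{j,b}\lambda_b,\qquad \alpha_b=\sum_j\be_{j,\epsilon_{j,b}},\qquad E_b=E_{\alpha_b}(\lambda_b).
\]
Let $v_{j,b}$ be the initial vector of $\Psi_j(T_j,z_{j,b})$. By (G1) and (G2), we have $\psi_j(T_j;x_b,v_{j,b})=\Psi_j(T_j,z_{j,b})$.

Apply the operators $E_b$, $b\in I$, to $\tau_\emptyset$ in increasing order of $b$. The normally ordered product of the $\Gamma_{\alpha_b}(\lambda_b)$ turns $\theta_j$ into $e^{\sum_{b,n}T_{j,n}z_{j,b}^n}\,\theta_j(T_j-\sum_b[z_{j,b}^{-1}])$. Each pair $b<c$ in $I$ contributes one factor $\zeta_{\alpha_c}$ from $U_{\alpha_c}$ and one factor~\eqref{eq:contraction}. By~\eqref{eq:balance} we have $\prod_jz_{j,c}=\zeta_{\alpha_c}x_c^{q-2}$, so the product of these two factors is
\[
\zeta_{\alpha_c}\,\frac{\prod_j(1-z_{j,b}/z_{j,c})}{(1-x_b/x_c)^{q-2}}
=\frac{\prod_j(z_{j,c}-z_{j,b})}{(x_c-x_b)^{q-2}}.
\]
By (G2), the result is exactly $\tau_I$. Consequently,
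\[
\sum_{I\sqcup J=\set\ell}\tau_I\otimes\tau_J=(E_\ell\otimes1+1\otimes E_\ell)\cdots(E_1\otimes1+1\otimes E_1)\,(\tau_\emptyset\otimes\tau_\emptyset),
\]
and $\Omega$ annihilates this vector by Theorem~\ref{th:casimir}.

Finally, we pass to the global statement. Since $\Omega$ has degree $0$, each Taylor coefficient of the left hand side of~\eqref{eq:global} is a finite sum. By (G1), it is a rational function of $x_1,\dots,x_\ell$ that is linear in each of the $q\ell$ vectors $v_{j,b}$. The initial vector of $\Psi_j(T_j,z)$ has the components $z^i(1+O(z^{-1}))$, $0\leq i<m$. So its values at the $m$ points $z=\epsilon\lambda_b$ form a basis of $\mathbb K^m$. We have shown that our multilinear form vanishes on all tuples of these basis vectors, so it vanishes identically over $\mathbb K$. The substitution $x_b=\lambda_b^m$ embeds $\Bbbk(x_1,\dots,x_\ell)$ into $\mathbb K$, and the theorem follows.
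\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

\subsection{The Potts model as a deformation}

Let $N$ be a positive integer. Denote by $\langle\cdot\rangle$ the centred Gaussian average over Hermitian $N\times N$ matrices $M_1,\dots,M_q$ with $\langle(M_i)_{ab}(M_j)_{b'a'}\rangle=P_{ij}\delta_{aa'}\delta_{bb'}$. By Wick's theorem~\cite{BIZ}, we have the equality of formal series
\begin{equation}\label{eq:wick}
Z_N=\bigl\langle e^{\sum_j\tr V_j(M_j)}\bigr\rangle,\qquad V_j(\mu)=s_j\mu+\frac td\,\mu^d.
\end{equation}
If we insert $\tr M_j^2$, its two factors are either paired with each other, or they replace one propagator $P_{ik}$ by $2P_{ij}P_{jk}$. By~\eqref{eq:xi} this gives
\begin{equation}\label{eq:insertion}
\bigl\langle\tr M_j^2\;e^{\sum_i\tr V_i(M_i)}\bigr\rangle=(N^2P_{jj}+\xi_j)Z_N.
\end{equation}

The next lemma is a form of Kazakov's reduction to eigenvalues~\cite{Kaz88}. It holds for any $q$ and any potentials $V_j$ with formal coefficients and linear terms $s_j\mu$.

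\begin{lemma}\label{lem:eigen}
Let $\rho$ be the standard Gaussian measure on $\mathbb R$, and let
$f_j(x)=e^{\frac{u_j}2\partial_\mu^2}e^{V_j(\mu)}\big|_{\mu=w_jx}$. Then
\begin{equation}\label{eq:eigen}
G_N\,(w_1\cdots w_q)^{N(N-1)/2}\,Z_N=\frac1{N!}\int\frac{\prod_j\Wr\bigl(f_j(x_1),\dots,f_j(x_N)\bigr)}{\Delta(x)^{q-2}}\prod_bd\rho(x_b).
\end{equation}
\end{lemma}

\begin{proof}
The coefficients of both sides are polynomial in $u,w$, so we may assume $u_j,w_j>0$. Then $M_j=w_jX+Y_j$, where $X,Y_1,\dots,Y_q$ are independent Gaussian matrices with variances $1,u_1,\dots,u_q$. Averaging over $Y_j$ is the exponential of $u_j/2$ times the matrix Laplacian. On invariant polynomials, written in the eigenvalues $\mu_b$, this Laplacian equals $\Delta(\mu)^{-1}\circ\sum_b\partial_{\mu_b}^2\circ\Delta(\mu)$, see~\cite{HC}. Since $\Delta(\mu)\prod_be^{V_j(\mu_b)}=\det\bigl(\partial_{s_j}^{i-1}e^{V_j(\mu_b)}\bigr)$, the average of $e^{\tr V_j(M_j)}$ over $Y_j$ is
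\[
\Wr\bigl(f_j(x_1),\dots,f_j(x_N)\bigr)\big/\Delta(w_jx),
\]
where the $x_b$ are the eigenvalues of $X$. Their law is $(N!\,G_N)^{-1}\Delta(x)^2\prod_bd\rho(x_b)$.
\end{proof}

The commutation relation $\mu\,e^{\frac u2\partial_\mu^2}=e^{\frac u2\partial_\mu^2}(\mu-u\partial_\mu)$ shows that, for the potentials~\eqref{eq:wick},
\begin{equation}\label{eq:ode}
\bigl(-tu_j\partial_{s_j}^m+\partial_{s_j}-u_js_j\bigr)f_j(x)=w_j\,x\,f_j(x).
\end{equation}
Let $u_j,w_j$ be nonzero numbers, and put $s_j=\gamma_jT_{j,1}$ and $\partial=\partial_{T_{j,1}}$. Then~\eqref{eq:ode} says that $e^{\beta_js_j}f_j(x)$ is an eigenfunction, with the eigenvalue $x$, of the operator
\begin{equation}\label{eq:L}
\partial^2-\frac{u_j\gamma_j}{w_j}T_{j,1}-\gamma_j^2\beta_j^2\quad(m=2),
\qquad
\partial^3-\frac{\gamma_j^2}{tu_j}\,\partial-\frac{u_j\gamma_j}{w_j}T_{j,1}\quad(m=3).
\end{equation}
Let $L_j$ be the Gelfand--Dickey solution with this initial value, and let $v_j(x)\in\cR_1^m$ be the initial vector of $e^{\beta_js_j}f_j(x)$. Corollary~\ref{cor:global}, applied to the Gaussian measure, produces a tau function. We write it as $\Theta=\sum_{N\geq0}\eta^N\tau_N(T)\ket N$.

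On the locus where $T_{j,n}=0$ for all $n>1$ we have $\psi_j=e^{\beta_js_j}f_j$, since both sides solve the same ordinary differential equation with the same initial vector. As $\partial_{T_{j,1}}=\gamma_j\partial_{s_j}$, Lemma~\ref{lem:eigen} gives on this locus
\begin{equation}\label{eq:tauN}
\tau_N=\theta_1\cdots\theta_q\,G_N\,K^{N(N-1)/2}\,e^{N\sum_j\beta_js_j}\,Z_N.
\end{equation}
This also holds for $N=0$, because every map has a face and so $Z_0=1$. Part (i) is proved.

\subsection{An equation of the hierarchy}

Let $D_{j,n}$ be the Hirota derivative in $T_{j,n}$.

\begin{lemma}\label{lem:first}
Every tau function satisfies, for each $N\in\Z/m\Z$,
\begin{equation}\label{eq:first}
D_{1,1}D_{2,1}\,\Theta_N\cdot\Theta_N=H\,\Theta_{N+1}\cdot\Theta_{N-1},
\qquad
H=\begin{cases}D_{3,1}D_{4,1},&m=2,\\ D_{3,1}^2+D_{3,2},&m=3.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Put $T'=T+y$ and $T''=T-y$. Then $\Omega$ involves only $y$ and $\partial_y$. We extract the coefficient of $y_{1,1}y_{2,1}\,\ket N\otimes\ket N$ from $\Omega(\Theta\otimes\Theta)$.

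The roots of rank $0$ and the second line of~\eqref{eq:Omega} act on $\Theta_N(T+y)\Theta_N(T-y)$ as a sum of $q$ operators. The $j$-th one involves only the variables $y_{j,n}$ and preserves the degree. It annihilates $1$, and it multiplies $y_{j,1}$ by
\[
-2m^{-q}\sum_{\epsilon\neq\epsilon'}|\epsilon-\epsilon'|^2-\frac2m=-4m^{2-q}-\frac2m=-2.
\]
Their total contribution is therefore $-4D_{1,1}D_{2,1}\,\Theta_N\cdot\Theta_N$.

The roots of rank $1$ act on $\Theta_{N-1}(T+y)\Theta_{N+1}(T-y)$, with the factor $\zeta_\alpha^{-1}$ coming from $U_\alpha\otimes U_\alpha^{-1}$. Their sum is
\[
[\lambda^0]\prod_{j=1}^q\frac1m\sum_\epsilon\epsilon^{-1}\mathcal X_j(\epsilon\lambda),
\qquad
\mathcal X_j(z)=e^{2\sum_ny_{j,n}z^n}\,e^{-\sum_n\frac{z^{-n}}n\partial_{y_{j,n}}}.
\]
The $j$-th factor retains the powers $\lambda^k$ of $\mathcal X_j(\lambda)$ with $k\equiv1\pmod m$. Take the coefficient of $y_{1,1}y_{2,1}$. For $j=1,2$ the highest term of the factor is then $2\lambda$. For $j\geq3$ it is $-\lambda^{-1}\partial_{y_{j,1}}$ if $m=2$, and $\frac12\lambda^{-2}(\partial_{y_{j,1}}^2-\partial_{y_{j,2}})$ if $m=3$. The product of the highest terms has degree $0$ in $\lambda$, so nothing else contributes. We get $4H\,\Theta_{N+1}\cdot\Theta_{N-1}$ for $m=2$ and $2H\,\Theta_{N+1}\cdot\Theta_{N-1}$ for $m=3$.

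For $m=3$ there remain the roots of rank $-1$. Their terms arise from those of rank $1$ by exchanging the tensor factors. This exchange fixes $\Theta\otimes\Theta$ and $y_{1,1}y_{2,1}\,\ket N\otimes\ket N$, so they contribute another $2H\,\Theta_{N+1}\cdot\Theta_{N-1}$.
\end{proof}

\subsection{The bilinear equations}

Let $N$ be a positive integer, and put $\tau_k=0$ for $k<0$. The coefficient of $\eta^{2N}$ in~\eqref{eq:first} reads
\begin{equation}\label{eq:canonical}
\sum_{r\in m\Z}D_{1,1}D_{2,1}\,\tau_{N+r}\cdot\tau_{N-r}=\sum_{r\in1+m\Z}H\,\tau_{N+r}\cdot\tau_{N-r}.
\end{equation}
We restrict it to the locus of~\eqref{eq:tauN} and cancel the square of the prefactor of $Z_N$ in~\eqref{eq:tauN}. Note that $G_{N+r}G_{N-r}/G_N^2=c_r$ for $|r|\leq N$, and $c_r=0$ for $|r|>N$. Hence $\tau_{N+r}\cdot\tau_{N-r}$ becomes $K^{r^2}c_r\,Z_{N+r}\cdot Z_{N-r}$. A first order Hirota derivative in $T_{j,1}$ commutes with multiplication of both arguments by $\theta_j$, so it becomes $\gamma_j(D_j+2r\beta_j)$.

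Let $m=2$. We divide~\eqref{eq:canonical} by $\gamma_1\gamma_2$ and use $K^2=\kappa$ and $K\gamma_3\gamma_4/(\gamma_1\gamma_2)=t^2u_3u_4w_1w_2$. The result is~\eqref{eq:cubic}.

Let $m=3$, and let $a=-\gamma_3^2/(tu_3)$ be the coefficient of $\partial$ in~\eqref{eq:L} for $j=3$. On our locus we have $2\partial^2\log\theta_3=\frac23a$, so $D_{3,1}^2$ becomes $\gamma_3^2D_3^2+\frac23a$. We also have $\partial_{T_{3,2}}\psi_3=(\partial^2+\frac23a)\psi_3$ there, and $a$ does not depend on $T_{3,1}$. In the proof of Lemma~\ref{lem:eigen}, applying $\partial_{s_3}^2$ to one argument of the Wronskian and summing over the arguments inserts $\sum_b\mu_b^2=\tr M_3^2$. By~\eqref{eq:insertion}, it follows that $D_{3,2}$ becomes $\gamma_3^2(D_{\xi_3}+4rNP_{33})+\frac43ra$. Altogether $H$ becomes
\[
\gamma_3^2\Bigl(D_3^2+D_{\xi_3}+4rNP_{33}-\frac{4r+2}{3tu_3}\Bigr).
\]
We divide~\eqref{eq:canonical} by $\gamma_1\gamma_2$ and use $K^3=\kappa$ and $K\gamma_3^2/(\gamma_1\gamma_2)=-tu_3w_1w_2$. The result is~\eqref{eq:quartic}.

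In both equations the coefficient of each monomial in $t,s$ is a polynomial in $N,u,w$. We have proved the equality for all positive integers $N$ and all nonzero $u_j,w_j$, so it holds identically. Theorem~\ref{th:main} is proved.

\begin{remark}
The terms with $|r|=2$ can be tested by direct Gaussian integration. Take $N=2$ and $s=0$. The coefficient of $t^6u_1u_2u_3^2u_4^2(w_1w_2w_3w_4)^2$ in~\eqref{eq:cubic} reads $573792+96=573888$, where $96$ comes from $r=\pm2$. The coefficient of $t^3u_1u_2u_3w_1^3w_2^3w_3^2$ in~\eqref{eq:quartic} reads $147336=147312+24$, where $24$ comes from $r=-2$.
\end{remark}

\section{Generalized setting}\label{sec:generalized}

Corollary~\ref{cor:global} holds for any functional $\rho$. This freedom covers the dilute Potts model, cf.~\cite{ZJ}. Allow additional vertices of a new colour $0$, called vacancies, of any degree $k\geq1$ and with formal weights $g_k$. Extend $P_{ij}$ to $0\leq i,j\leq q$ by introducing a variable $w_0$ and setting $u_0=0$. Let the sum in~\eqref{eq:xi} include $i=0$.

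\begin{theorem}
Theorem~\ref{th:main} holds for the model with vacancies, with the same equations~\eqref{eq:cubic} and~\eqref{eq:quartic}.
\end{theorem}

\begin{proof}
The vacancies correspond to the matrix $M_0=w_0X$. In Lemma~\ref{lem:eigen} they multiply $d\rho(x)$ by $\exp\sum_kg_k(w_0x)^k/k$, which gives a functional with values in $\C[[g_1,g_2,\dots]]$. The rest of Section~\ref{sec:proof} is unchanged.
\end{proof}

We now return to three colours without vacancies. If two of them are cubic, there is also a hierarchy all of whose times count vertices. Let the colours $1$ and $2$ be as in~\eqref{eq:F} with $d=3$. Let the vertices of colour $3$ have arbitrary degrees $k$, with weights $p_k$. Thus $V_3(\mu)=\sum_kp_k\mu^k/k$ and $s_3=p_1$.

\begin{theorem}\label{th:pfaff}
In this model, for nonzero $u_j,w_j$, the sequence
\begin{equation}\label{eq:pfaff}
\Bigl(\frac{t^2u_1u_2}{w_1w_2}\Bigr)^{n(n-1)}(w_1w_2w_3)^{n(2n-1)}\,G_{2n}\,Z_{2n},\qquad n\geq0,
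\end{equation}
is a tau function of the Pfaff lattice in the times $p_k/k$.
\end{theorem}

\begin{proof}
Let $j\in\{1,2\}$, and let a prime denote $\partial_{s_j}$. Let $W_j$ be the determinant of the $2n$ functions $f_j,f_j',xf_j,xf_j',\dots,x^{n-1}f_j,x^{n-1}f_j'$ evaluated at $x_1,\dots,x_{2n}$. Row operations with~\eqref{eq:ode} give $\Wr(f_j(x_1),\dots,f_j(x_{2n}))=(-tu_j/w_j)^{-n(n-1)}W_j$. Okada's identity~\cite{Oka,IOTZ} states that, for arbitrary values of $f_j(x_b)$ and $f_j'(x_b)$,
\[
\frac{W_1W_2}{\Delta(x)}=\Pf\bigl(S(x_b,x_c)\bigr)_{b,c=1}^{2n},
\qquad
S(x,y)=\frac{\prod_{j=1}^2\bigl(f_j(x)f_j'(y)-f_j'(x)f_j(y)\bigr)}{y-x}.
\]
Substitute this into~\eqref{eq:eigen}. By de Bruijn's formula~\cite{dB} for the integral of a Pfaffian times a determinant, the expression~\eqref{eq:pfaff} equals $\Pf(B_{il})_{i,l=0}^{2n-1}$, where
\[
B_{il}=\iint S(x,y)\,\partial_{p_1}^if_3(x)\,\partial_{p_1}^lf_3(y)\,d\rho(x)\,d\rho(y).
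\]
Since $k\partial_{p_k}f_3=\partial_{p_1}^kf_3$, we have $k\partial_{p_k}B_{il}=B_{i+k,l}+B_{i,l+k}$. The leading principal Pfaffians of a skew-symmetric matrix with this time evolution form a tau function of the Pfaff lattice~\cite{ASvM}.
\end{proof}

\section{Application: counting coloured maps}\label{sec:application}

We return to the series~\eqref{eq:F}. Write $\nabla F=F(N+1)-2F(N)+F(N-1)$, and let subscripts of $F$ denote derivatives in the variables $s_j$. For $q=3$ and $\{i,j,k\}=\{1,2,3\}$ put $C_k=P_{ij}P_{kk}-P_{ik}P_{jk}$.

\begin{corollary}\label{cor:three}
Let $q=d=3$, and let $P$ be an arbitrary symmetric matrix. Then~\eqref{eq:three} holds. Moreover, for every fixed $N$,
\begin{equation}\label{eq:pde}
F_{23}(C_2F_{122}-C_3F_{133})+F_{13}(C_3F_{233}-C_1F_{112})+F_{12}(C_1F_{113}-C_2F_{223})=0.
\end{equation}
\end{corollary}

\begin{proof}
Put $u_4=w_4=0$ in~\eqref{eq:cubic}. Only $r=0,\pm1$ survive, and the terms with $r=\pm1$ are equal. Divide by $2Z_N^2$ and note that $w_1w_2=P_{12}$ and $w_1w_2u_3=C_3$. This gives~\eqref{eq:three} for $P_{ij}=w_iw_j+u_i\delta_{ij}$. Every complex symmetric $3\times3$ matrix with nonzero off-diagonal entries has this form, so~\eqref{eq:three} holds for all $P$ by polynomiality.

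By~\eqref{eq:three} and its images under permutations of the colours, for generic $P$ the form $\omega=C_1^{-1}F_{23}\,ds_1+C_2^{-1}F_{13}\,ds_2+C_3^{-1}F_{12}\,ds_3$ is $Ne^{\nabla F}$ times an exact form. Hence $\omega\wedge d\omega=0$, which is~\eqref{eq:pde}.
\end{proof}

For cubic maps the leaves can be eliminated. For arbitrary $P$ let $\xi_j$ be the derivation defined by $\xi_jP_{ik}=2P_{ij}P_{jk}$, so that~\eqref{eq:insertion} still holds. Put
\[
\Phi(N)=F(N)|_{s=0},\qquad A_i(N)=\sum_jP_{ij}\bigl(N^2P_{jj}+\xi_j\Phi(N)\bigr).
\]

\begin{corollary}\label{cor:recurrence}
The generating function of cubic maps of all genera with vertices coloured in three colours and arbitrary edge weights satisfies
\begin{equation}\label{eq:recurrence}
\nabla\Phi=\log\frac{P_{12}+t^2N^{-1}\sum_jP_{1j}\,\xi_jA_2(N)}{P_{12}-t^2C_3\bigl(A_3(N+1)-A_3(N-1)\bigr)}.
\end{equation}
\end{corollary}

\begin{proof}
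Gaussian integration by parts and~\eqref{eq:insertion} give $F_i=\sum_jP_{ij}(Ns_j+tN^2P_{jj}+t\,\xi_jF)$. Hence at $s=0$ we have
\begin{equation}\label{eq:leaves}
F_i=tA_i,\qquad F_{ik}=NP_{ik}+t^2\sum_jP_{ij}\,\xi_jA_k.
\end{equation}
Substitute these expressions into~\eqref{eq:three}.
\end{proof}

The coefficient of $t^n$ on the right hand side of~\eqref{eq:recurrence} involves only maps with at most $n-2$ vertices. The first step gives $[t^2]\nabla\Phi=N\sum_{j,k}(3P_{jj}P_{jk}P_{kk}+P_{jk}^3)$. This agrees with the contribution $\frac12N^3\sum P_{jj}P_{jk}P_{kk}+\frac16(N^3+N)\sum P_{jk}^3$ of the three cubic maps with two vertices. The substitution~\eqref{eq:leaves} removes the leaves from the four-state equation~\eqref{eq:cubic} as well.

\begin{corollary}\label{cor:poly}
Let $(q,d)=(4,3)$ or $(3,4)$. Equation~\eqref{eq:cubic}, respectively~\eqref{eq:quartic}, determines $F$ recursively from $F|_{t=0}$, $F(0)=0$, and $F(1)$. The polynomial $[t^n]F$ can be computed in a number of arithmetic operations that is polynomial in $n$. In particular, this holds for the sum of the Potts partition functions of all rooted maps of any given genus with $n$ vertices of degree $d$, for $q\leq4$ if $d=3$ and for $q\leq3$ if $d=4$.
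\end{corollary}

\begin{proof}
A map with $n$ inner vertices has $O(n)$ leaves, edges, and faces. So $F^{(n)}=[t^n]F$ is a polynomial of degree $O(n)$ in the fixed set of variables $N,u,w,s$. We have $F^{(0)}=\frac N2\sum P_{ij}s_is_j$, and
\[
e^{F(1)-F^{(0)}(1)}=e^{\frac12\sum_{i,j}P_{ij}\partial_{\mu_i}\partial_{\mu_j}}\,e^{\frac td\sum_j\mu_j^d}\,\Big|_{\mu_i=\sum_jP_{ij}s_j}.
\]
This formula computes $F(1)$ up to order $t^n$ in polynomially many operations.

Divide the bilinear equation by $2Z_N^2$. Its $r$-th term becomes $e^{F(N+r)-2F(N)+F(N-r)}$ times a polynomial in the derivatives of $F(N\pm r)$. The exponent is $O(t)$, because $F^{(0)}$ is linear in $N$. Apart from $F_{12}$ on the left and $Nw_1w_2\,e^{\nabla F}$ on the right, all terms carry an explicit positive power of $t$. Hence, for $n\geq1$, the coefficient of $t^n$ reads
\[
\bigl(\partial_{s_1}\partial_{s_2}-Nw_1w_2\nabla\bigr)F^{(n)}=R^{(n)},
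\]
where $R^{(n)}$ is expressed through $F^{(0)},\dots,F^{(n-1)}$. Only $|r|=O(\sqrt n)$ contribute to $R^{(n)}$, and all polynomials that occur have degree $O(n)$. So $R^{(n)}$ is computed in polynomially many operations.

Decompose $F^{(n)}$ into homogeneous components in $s$ and proceed downwards from the top degree. At each step the equation gives the second difference in $N$ of the next component. A polynomial in $N$ is recovered from its second difference and its values at $N=0$ and $N=1$. This determines $F^{(n)}$ at polynomial cost.

Finally, set $s=0$, put $w_j=1$ and $u_j=\nu-1$ for the colours in use, and put $u_j=w_j=0$ for the others. Then $d\cdot n\cdot[N^f]F^{(n)}$ is the required sum over rooted maps of genus $g$, where $2-2g=n-dn/2+f$.
\end{proof}

\appendix

\section{The twisted realization}\label{sec:appendix}

Here we explain how Theorem~\ref{th:casimir} follows from the standard construction. Let $\mathfrak g$ be the simple Lie algebra with the root lattice $Q$. Identify its Cartan subalgebra $Q\otimes\C$ with the arrays whose rows sum to zero, with the standard form. Multiplication of the index $\epsilon$ by a primitive $m$-th root of unity is an isometry $\sigma$ of $Q$ without nonzero fixed vectors. The $\sigma$-twisted Heisenberg algebra acts on $\C[T]$ by
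\begin{equation}\label{eq:heis}
\alpha_{-n/m}=\frac nm\sum_j\hat\alpha_{j,n}T_{j,n},\qquad
\alpha_{n/m}=\frac1m\sum_j\hat\alpha_{j,-n}\,\partial_{T_{j,n}}.
\end{equation}

The result of~\cite{Lep,KP}, see also~\cite{BK}, is the following. There is an irreducible projective representation $\alpha\mapsto\widetilde U_\alpha$ of $Q$ on a finite-dimensional space $\mathcal V$ such that $\C[T]\otimes\mathcal V$ is a level one module over the affine algebra of $\mathfrak g$, twisted by a lift of $\sigma$. In this module the Cartan currents have the modes~\eqref{eq:heis}, and the currents of the root vectors are $x^{-1}\widetilde U_\alpha\Gamma_\alpha(\lambda)$, where $x=\lambda^m$.

We first identify $\widetilde U_\alpha$. By~\eqref{eq:contraction} and~\eqref{eq:balance},
\[
\cN_{\alpha\alpha'}(h)\big/\cN_{\alpha'\alpha}(h^{-1})=\zeta_{\alpha'}^{r_\alpha}\,\zeta_\alpha^{-r_{\alpha'}}.
\]
Locality of the currents therefore forces $\widetilde U_\alpha\widetilde U_{\alpha'}=\zeta_\alpha^{r_{\alpha'}}\zeta_{\alpha'}^{-r_\alpha}\,\widetilde U_{\alpha'}\widetilde U_\alpha$. The operators $U_\alpha$ satisfy the same relations, and they act irreducibly on $\C^m$. The commutators determine an irreducible finite-dimensional projective representation of a lattice up to isomorphism and rescaling of the operators. Hence we may take $\mathcal V=\C^m$, with each $\widetilde U_\alpha$ proportional to $U_\alpha$.

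Normalize the root vector of $\alpha$ so that its current is $x^{-1}U_\alpha\Gamma_\alpha(\lambda)$. The dual root vector has the current $b_\alpha x^{-1}U_\alpha^{-1}\Gamma_{-\alpha}(\lambda)$ for some constant $b_\alpha$. At level one, the product of these two currents at the points $x$ and $x'$ has the leading singularity $(x-x')^{-2}$. So $b_\alpha=\lim_{h\to1}\cN_{\alpha\alpha}(h)/(1-h^m)^2$. This limit is $m^{-q}$ for the roots of rank $\pm1$. For $\alpha=\be_{j,\epsilon}-\be_{j,\epsilon'}$ it is $m^{-2}|\epsilon-\epsilon'|^{-2}$, which equals $m^{-q}$ as well.

Let $J^i$ and $J_i$ be dual bases of $\mathfrak g$, and let $L_0=\sum_{j,n}\frac nmT_{j,n}\partial_{T_{j,n}}+q\frac{m^2-1}{24m}$ be the energy operator of the twisted module. By~\eqref{eq:heis} and the value of $b_\alpha$, the operator~\eqref{eq:Omega} is
\[
\Omega=\sum_i\sum_{k\in\frac1m\Z}(J^i)_k\otimes(J_i)_{-k}-L_0\otimes1-1\otimes L_0.
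\]
Consider its commutator with $J_l\otimes1+1\otimes J_l$, where $J_l$ is the $l$-th mode of a current. The terms with structure constants cancel by invariance of the form. The central terms give $-l\,(J_l\otimes1+1\otimes J_l)$. They are cancelled by the terms with $L_0$, since $[L_0,J_l]=-lJ_l$. This proves Theorem~\ref{th:casimir}.

\end{document}
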